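\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rp}{\mathcal R_p}
\newcommand{\Tp}{\mathcal T_p}
\newcommand{\Kp}{\mathcal K_p}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[Exact norms for the finite Hilbert transform]
{Exact norms for the finite Hilbert transform \\ in function spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a homogeneous $L^p$-inequality between a complex function and its Hilbert transform is valid as soon as it holds for an explicit family of Jacobi functions, indexed by three complex numbers. This determines the $L^p$-norm of $aI+bT$, for $T$ the finite or the ordinary Hilbert transform and all complex $a,b$, a problem going back to Gohberg and Krupnik. It also gives the best resolvent bound in Widom's spectral theorem that is valid for all measurable sets, and the optimal norm of $aI+bT$ in every rearrangement invariant space with non-trivial Boyd indices. Finally, the norm of $T$ is unchanged for functions with values in the Schatten $p$-class, and the constant conjectured by Gohberg and Krein for triangular truncation is correct for all $p$.
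\end{abstract}

\maketitle

\section{Introduction}\label{S1}

The spectra of the classical singular integral operators over curves are known explicitly in many function spaces. Their norms, and those of their resolvents, are known in very few cases. Both questions concern inequalities between a function and its transform: the first asks whether an inequality holds, the second asks for its best constant. We give a finite-dimensional test for all such homogeneous inequalities in $L^p$ and apply it to the finite Hilbert transform.

Let $1<p<\infty$. For $f\in L^p(\R)$ put
$$
(Sf)(t)=\frac1{\pi i}\,\mathrm{p.v.}\int_\R\frac{f(x)}{x-t}\,dx .
$$
For a measurable set $E\subseteq\R$ of positive measure, let $T_Ef=\chi_ES(\chi_Ef)$, acting in $L^p(E)$. The finite Hilbert transform is $T=T_{(-1,1)}$. Its spectrum is the lens
$$
\Rp=\{\pm1\}\cup\Big\{\lambda\in\C:\ \frac1{2\pi}\Big|\arg\frac{1+\lambda}{1-\lambda}\Big|\le\Big|\frac12-\frac1p\Big|\Big\}.
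$$

\begin{theorem}[Widom, \cite{W}]\label{widom}
The spectrum of $T$ in $L^p(-1,1)$ is $\Rp$.
\end{theorem}

For $p<2$, the interior points of $\Rp$ are eigenvalues. J\"orgens, \cite[Theorem 13.9]{J}, identified the eigenfunctions as
\begin{equation}\label{xi}
\xi_\lambda(x)=\frac1{\sqrt{1-x^2}}\Big(\frac{1-x}{1+x}\Big)^{z(\lambda)},\qquad z(\lambda)=\frac1{2\pi i}\log\frac{1+\lambda}{1-\lambda}.
\end{equation}
Curbera, Okada and Ricker, \cite{COR}, carried this theory over to rearrangement invariant (r.i.) spaces. They described the spectrum and its parts in every separable r.i.\ space whose Boyd indices are equal and non-trivial; see also \cite{COR2}.

The quantitative side of the theory begins with the norm of $aI+bS$. This problem originates in the work of Gohberg and Krupnik, \cite{GK}; its history is told in \cite{Kr}. For $p=2$ the norm is $\max|a\pm b|$. For $p\neq2$ the cases known to us are, up to scalar multiples, those in the table below. Here $p^*=\max\{p,p'\}$, with $p'$ the conjugate index.

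\medskip
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
operator & norm in $L^p$ & source\\ \hline
$S$ & $\cot(\pi/2p^*)$ & Pichorides, Cole, \cite{P}, \cite{Ga}\\ \hline
$(I\pm S)/2$ & $1/\sin(\pi/p)$ & Hollenbeck--Verbitsky, \cite{HV}\\ \hline
$aI+ibS$, $a,b\in\R$ & a maximum over $\R$ & Hollenbeck--Kalton--Verbitsky, \cite{HKV}\\ \hline
\end{tabular}
\end{center}
\medskip

For the equality of the norms of $T$ and $S$ see \cite{ME}, and for related inequalities see \cite{Ka}, \cite{Me}. In each case in the table the lower bound comes from powers $|x|^{\gamma}$. The upper bound comes from a subharmonic minorant, which is guessed and then verified by a computation specific to that case. A duality theorem of Cole, \cite{Ga}, \cite{HKV}, says that a (pluri)subharmonic minorant exists whenever the inequality is true, but gives no finite procedure for deciding this.

We provide such a procedure. Let $\Tp$ be the set of $(\zeta_1,\zeta_2,\zeta_3)\in\C^3$ for which
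$$
\phi_1=p\Im(\zeta_2-\zeta_1)\quad\text{and}\quad\phi_2=p\Im(\zeta_3-\zeta_2)
$$
satisfy $\phi_1<\pi$, $\phi_2<\pi$ and $\phi_1+\phi_2>\pi$. These are two exterior angles of a triangle with sides
\begin{equation}\label{ell}
\ell_1=\sin\phi_2,\qquad\ell_2=-\sin(\phi_1+\phi_2),\qquad\ell_3=\sin\phi_1 .
\end{equation}
Let $\Phi\colon\C^2\to\R$ be continuous, with $\Phi(cv,cw)=|c|^p\Phi(v,w)$ for all $c\in\C$. Our main result, Theorem \ref{main}, states that
$$
\int_\R\Phi(f,Sf)\ge0\ \text{ on }L^p(\R)
\iff
\sum_{j=1}^3\ell_j\Phi(\cosh\zeta_j,\sinh\zeta_j)\ge0\ \text{ on }\Tp .
$$
The right side is the left side for a family of functions containing the eigenfunctions \eqref{xi}. It follows that, for all $a,b\in\C$, both $aI+bS$ and $aI+bT$ have norm $N_p(a,b)$, where
\begin{equation}\label{Np}
N_p(a,b)^p=\sup_{\Tp}\ \frac{\sum_{j=1}^3\ell_j\,|a\cosh\zeta_j+b\sinh\zeta_j|^p}{\sum_{j=1}^3\ell_j\,|\cosh\zeta_j|^p}.
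\end{equation}

Section \ref{S2} collects notation and the subharmonicity argument. The idea of using a subharmonic function of the product of the analytic part of $f$ and the conjugate of its co-analytic part is due to Hollenbeck and Verbitsky, \cite{HV}.

In Section \ref{S3} we prove the main result. The new ingredient is Proposition \ref{tri}: a function has a trigonometrically convex minorant if it assigns a non-negative perimeter to every triangle.

Section \ref{S4} establishes \eqref{Np}. We also show that three points are needed: powers $|x|^\gamma$ do not determine the norm in general (Proposition \ref{two}).

Section \ref{S5} is a quantitative form of Theorem \ref{widom}. For every $\lambda\notin\Rp$ we find the least bound for $(\lambda I-T_E)^{-1}$ that is valid for all sets $E$. Close to the smooth part of $\partial\Rp$, the resolvent of $T$ has norm exactly $1/\dist(\lambda,\Rp)$.

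In Section \ref{S6} we pass to r.i.\ spaces. Up to equivalent renorming, the norm of $aI+bT$ is determined by \eqref{Np} and the Boyd indices.

Section \ref{S7} concerns matrix-valued functions. Gohberg and Krein, \cite[Ch.~III]{GKr}, showed that the best constant in Macaev's theorem on Volterra operators, that is, for triangular truncation in the Schatten $p$-class, is at least $\cot(\pi/2p^*)$. They proved equality for $p=2^k$ and conjectured it for all $p$. We deduce the conjecture from a theorem of Hein\"avaara, \cite{He}. We have not found this deduction in the literature.

As in \cite{HKV}, our constants are finite-dimensional suprema, not elementary expressions. Two questions are left open: the resolvent norm for the single interval when $\lambda$ is far from $\Rp$, and the matrix-valued problem for general complex $a,b$.

\section{Preliminaries}\label{S2}

Functions are complex-valued and $1<p<\infty$. The operator $S$ is the Fourier multiplier with symbol $\sgn\xi$. It acts as $I$ on the Hardy space $H^p$ of the upper half-plane and as $-I$ on that of the lower half-plane. It commutes with translations and positive dilations. The Hermitian adjoint of $T_E$ in $L^p(E)$ is $T_E$ in $L^{p'}(E)$. We write $\mathcal D$ for the dense subspace of $L^p(\R)$ of functions whose Fourier transform belongs to $C_c^\infty(\R\setminus\{0\})$.

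For r.i.\ spaces $X$ on $(-1,1)$ we follow \cite{BS}; in particular, they have the Fatou property. The decreasing rearrangement of $f$ is $f^*$. The Boyd indices $\underline\alpha_X\le\overline\alpha_X$ are normalized to equal $1/p$ for $L^p$. They are called non-trivial if they lie in $(0,1)$.

A function $u\colon\R\to\R$ is \emph{trigonometrically convex} if
\begin{equation}\label{tc}
u(\theta)\le s\,u(\alpha)+t\,u(\beta)
\end{equation}
whenever $\alpha<\theta<\beta<\alpha+\pi$ and $e^{i\theta}=se^{i\alpha}+te^{i\beta}$ with $s,t>0$. Equivalently, $u$ is continuous and $u''+u\ge0$ as a distribution; see \cite{Le}. Let $\Kp$ be the set of such functions having period $p\pi$. For $u\in\Kp$ put
$$
W_u(re^{i\psi})=r^{p/2}u(p\psi/2),\qquad U_u(v,w)=W_u\big((v+w)\overline{(v-w)}\big).
$$
The function $W_u$ is continuous on $\C$ and subharmonic away from $0$, hence subharmonic on $\C$. Moreover,
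\begin{equation}\label{U}
U_u(cv,cw)=|c|^pU_u(v,w),\qquad U_u(\cosh\zeta,\sinh\zeta)=u(p\Im\zeta).
\end{equation}

\begin{lemma}\label{sub}
Let $V$ be continuous in the closed upper half-plane and subharmonic in its interior, with $|V(z)|\le C(1+|z|)^{-2}$. Then $\int_\R V\ge0$.
\end{lemma}

\begin{proof}
Since $V$ is majorized by its Poisson integral,
$\pi tV(it)\le\int_\R t^2(x^2+t^2)^{-1}V(x)\,dx$ for $t>0$. Let $t\to\infty$.
\end{proof}

\begin{lemma}\label{pos}
If $u\in\Kp$ and $f\in L^p(\R)$, then $\int_\R U_u(f,Sf)\ge0$.
\end{lemma}

\begin{proof}
The integral depends continuously on $f$, so we may take $f\in\mathcal D$. Then $f+Sf$ and $\overline{f-Sf}$ extend to entire functions which decay faster than any power in the closed upper half-plane. Apply Lemma \ref{sub} to the composition of $W_u$ with their product.
\end{proof}

\section{A three-point principle for the Hilbert transform}\label{S3}

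We begin with the test functions. Let $I_1=(-\infty,-1)$, $I_2=(-1,1)$ and $I_3=(1,\infty)$. For a triple in $\Tp$ write $\theta_j=p\Im\zeta_j$. The numbers \eqref{ell} are positive and satisfy $\sum_j\ell_je^{i\theta_j}=0$. This relation determines them up to a common factor.

\begin{proposition}\label{test}
Let $(\zeta_1,\zeta_2,\zeta_3)\in\Tp$. Put $\alpha=(\zeta_2-\zeta_1)/\pi i$, $\beta=(\zeta_3-\zeta_2)/\pi i$ and
$$
c(x)=|x+1|^{-\alpha}|x-1|^{-\beta}.
$$
The function $f$ equal to $c\cosh\zeta_j$ on $I_j$ belongs to $L^p(\R)$, and $Sf=c\sinh\zeta_j$ on $I_j$. Moreover, $\int_{I_j}|c|^p=\kappa\ell_j$ with $\kappa>0$ independent of $j$.
\end{proposition}

\begin{proof}
We have $|c(x)|^p=|x+1|^{-\phi_1/\pi}|x-1|^{-\phi_2/\pi}$, which is integrable by the definition of $\Tp$. Let $F_+$ and $F_-$ be the principal branch of $(z+1)^{-\alpha}(z-1)^{-\beta}$ in the upper and in the lower half-plane. Both satisfy $|F_\pm(x+iy)|\le C|c(x)|$, so they belong to the respective spaces $H^p$. Their boundary values on $I_j$ are $c\,e^{\pm(\zeta_j-\zeta_3)}$. Hence
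$$
f=\tfrac12\big(e^{\zeta_3}F_++e^{-\zeta_3}F_-\big),\qquad Sf=\tfrac12\big(e^{\zeta_3}F_+-e^{-\zeta_3}F_-\big),
$$
which gives the first assertion.

The function $(z+1)^{-\phi_1/\pi}(z-1)^{-\phi_2/\pi}$ lies in $H^1$ of the upper half-plane, so its integral over $\R$ vanishes. On $I_j$ it equals $|c|^pe^{i(\theta_j-\theta_3)}$. Thus $\sum_je^{i\theta_j}\int_{I_j}|c|^p=0$, which gives the second assertion.
\end{proof}

\begin{remark}
For $\zeta_1=-\pi i/2$, $\zeta_3=\pi i/2$ and $\tanh\zeta_2=\lambda$, the function $f$ is supported in $[-1,1]$ and is a multiple of $\xi_\lambda$. Such triples belong to $\Tp$ only when $p<2$.
\end{remark}

A \emph{relation} is a finite family of real numbers $\theta_j$, with coefficients $c_j\ge0$, such that $\sum_jc_je^{i\theta_j}=0$. It is \emph{short} if the $\theta_j$ lie in an interval of length less than $2\pi$. Consider a short relation with positive coefficients and at most three distinct points. It has one of two forms.
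\begin{itemize}
\item A \emph{pair}: the points are $\theta$ and $\theta+\pi$, and the coefficients are equal.
\item A \emph{triangle}: the points are $\theta_1<\theta_2<\theta_3$, both gaps are less than $\pi$, and $\theta_3-\theta_1>\pi$.
\end{itemize}
Conversely, any three points as in the second item carry such a relation.

Call $m\colon\R\to\R$ \emph{admissible} if $\sum_jc_jm(\theta_j)\ge0$ for every pair and every triangle. The same inequality then holds for every short relation. Indeed, by Carath\'eodory's theorem, a relation is a sum of relations each involving at most three of its points.

\begin{proposition}\label{tri}
Every admissible function $m$ has a trigonometrically convex minorant with the same periods as $m$.
\end{proposition}

\begin{proof}
Let $\mathcal M$ be the set of admissible functions $v\le m$. Each of them satisfies $v(\theta)\ge-m(\theta+\pi)$. So the pointwise infimum of a chain in $\mathcal M$ is finite, and it is again admissible. By Zorn's lemma, $\mathcal M$ has a minimal element $v$.

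Fix $\alpha<\theta<\beta<\alpha+\pi$ and $s,t$ as in \eqref{tc}. Define $\tilde v(\theta)=sv(\alpha)+tv(\beta)$, and let $\tilde v=v$ at all other points. We claim that $\tilde v$ is admissible.

Take a pair or a triangle containing $\theta$. Substituting $se^{i\alpha}+te^{i\beta}$ for $e^{i\theta}$ gives a relation $R$ with at most four points. We must show that the sum of $v$ over $R$ is non-negative. This holds if $R$ is short.

Suppose that $R$ is not short. Then some point $\theta''$ of the original relation satisfies $\theta''\ge\alpha+2\pi$ or $\theta''\le\beta-2\pi$. By symmetry, assume the former. Then $\theta''-\theta>\pi$, so the original relation is a triangle $\theta<\theta'<\theta''$. Therefore
$$
\beta<\alpha+\pi\le\theta''-\pi<\theta'<\theta+\pi<\beta+\pi .
$$
It follows that both $(\alpha,\beta,\theta')$ and $(\beta,\theta',\theta'')$ are triangles. Sums over relations do not change if a linear combination of $\cos$ and $\sin$ is subtracted from $v$. Since $0<\theta'-\beta<\pi$, we may therefore suppose that $v(\beta)=v(\theta')=0$. The two triangles now give $v(\alpha)\ge0$ and $v(\theta'')\ge0$. So the sum over $R$ is non-negative, and the claim is proved.

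By minimality, $\tilde v(\theta)<v(\theta)$ is impossible. Hence $v$ satisfies \eqref{tc}. The supremum of all trigonometrically convex minorants of $m$ is thus finite. It satisfies \eqref{tc} and inherits every period of $m$.
\end{proof}

The discontinuities permitted in the next result are needed in Section \ref{S5}.

\begin{proposition}\label{min}
Let $\varphi\colon\C\to\R$ have period $\pi i$ and be continuous at each point where $\cosh\zeta\ne0$. Suppose that $\sum_j\ell_j\varphi(\zeta_j)\ge0$ on $\Tp$. Then there is $u\in\Kp$ with $u(p\Im\zeta)\le\varphi(\zeta)$ for all $\zeta\in\C$.
\end{proposition}

\begin{proof}
Let $p\Im(\zeta_2-\zeta_1)=\pi$ and put $\zeta_3=\zeta_2+\pi i/2p$. Since $0<\pi/p<\pi$, the function $\varphi$ is continuous at one of $\zeta_1,\zeta_2$ at least. Move that point vertically towards the other by a small $\varepsilon>0$. The resulting triple lies in $\Tp$, and $(\ell_1,\ell_2,\ell_3)\to(1,1,0)$ as $\varepsilon\to0$. Hence
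\begin{equation}\label{pair}
\varphi(\zeta_1)+\varphi(\zeta_2)\ge0 .
\end{equation}
In particular, $m(\theta)=\inf\{\varphi(\zeta):p\Im\zeta=\theta\}$ is finite. It has period $p\pi$, and it is admissible by \eqref{pair} and the hypothesis. Apply Proposition \ref{tri}.
\end{proof}

\begin{theorem}\label{main}
Let $1<p<\infty$ and let $\Phi\colon\C^2\to\R$ be continuous, with $\Phi(cv,cw)=|c|^p\Phi(v,w)$ for all $c,v,w\in\C$. The following conditions are equivalent.
\begin{itemize}
\item[(a)] $\int_\R\Phi(f,Sf)\ge0$ for every $f\in L^p(\R)$.
\item[(b)] $\sum_{j=1}^3\ell_j\Phi(\cosh\zeta_j,\sinh\zeta_j)\ge0$ for every triple in $\Tp$.
\item[(c)] $U_u\le\Phi$ on $\C^2$ for some $u\in\Kp$.
\end{itemize}
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b) For the function of Proposition \ref{test}, the integral in (a) is $\kappa$ times the sum in (b).

(b)$\Rightarrow$(c) Apply Proposition \ref{min} to $\varphi(\zeta)=\Phi(\cosh\zeta,\sinh\zeta)$. By \eqref{U}, we get $U_u\le\Phi$ on all complex multiples of the points $(\cosh\zeta,\sinh\zeta)$. These are dense in $\C^2$.

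(c)$\Rightarrow$(a) This is Lemma \ref{pos}.
\end{proof}

\section{The norm of $aI+bT$ in the $L^p$ spaces}\label{S4}

Two consecutive points of a triple in $\Tp$ cannot both be zeros of $\cosh$. So the denominator in \eqref{Np} never vanishes.

\begin{theorem}\label{norm}
Let $1<p<\infty$ and $a,b\in\C$, and let $E\subseteq\R$ have positive measure. The norm of $aI+bT_E$ in $L^p(E)$ is $N_p(a,b)$.
\end{theorem}

\begin{proof}
For $C\ge0$ put $\Phi(v,w)=C^p|v|^p-|av+bw|^p$. Condition (a) of Theorem \ref{main} says that $\|aI+bS\|\le C$, and condition (b) says that $N_p(a,b)\le C$. This settles the case $E=\R$ and gives the upper bound for every $E$.

For the lower bound, translate $E$ so that $0$ is a point of density. For $r>0$ the operators $T_{rE}$ and $T_E$ are isometrically similar. As $r\to\infty$, the operators $\chi_{rE}(aI+bS)\chi_{rE}$ converge strongly to $aI+bS$. Hence $\|aI+bS\|\le\|aI+bT_E\|$.
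\end{proof}

\begin{remark}
(a) Let $K\subseteq\C^2$ be compact. The supremum of $\|aI+bS\|$ over all measurable coefficients $(a,b)\colon\R\to K$ is given by \eqref{Np}, with each term of the numerator maximized over $K$. For the upper bound, use $\Phi=C^p|v|^p-\max_K|av+bw|^p$. For the lower bound, take coefficients which are constant on each $I_j$.

(b) Let $P_\pm=(I\pm S)/2$. Theorem \ref{main} gives in the same way the best constants in both inequalities between $\|f\|_p$ and $\|(|P_+f|^s+|P_-f|^s)^{1/s}\|_p$, for all $p>1$ and $s>0$. For explicit values in various ranges see \cite{HV}, \cite{Ka}, \cite{Me}.
\end{remark}

Consider now degenerate triangles, as in \eqref{pair}. With $\zeta=\zeta_2-\zeta_1$, the matrix
$$
\Sigma(\zeta)=\frac1{\sinh\zeta}\begin{pmatrix}-\cosh\zeta&1\\-1&\cosh\zeta\end{pmatrix}
$$
maps $(\cosh\zeta_1,\cosh\zeta_2)$ to $(\sinh\zeta_1,\sinh\zeta_2)$. For $\Im\zeta=\pi/p$ this is the Mellin symbol of $S$, which describes its action on powers. So degenerate triangles contribute to \eqref{Np} the number
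$$
n_p(a,b)=\sup_{\Im\zeta=\pi/p}\|aI+b\Sigma(\zeta)\|_{\ell^p_2\to\ell^p_2}.
$$
In every case in the table of Section \ref{S1}, the norm equals $n_p(a,b)$. This pattern does not persist.

\begin{proposition}\label{two}
For each sufficiently large $p$, we have $n_p(1,\delta)<N_p(1,\delta)$ for all sufficiently small $\delta>0$.
\end{proposition}

\begin{proof}
Let $p>2$ and $\Im\zeta=\pi/p$. Then
$$
|\sinh\zeta|\ge\sin(\pi/p),\qquad|\Re\coth\zeta|\le1/\sin(2\pi/p),
$$
and $\Sigma(\zeta)$ is bounded uniformly in $\zeta$. For a unit vector $w\in\ell^p_2$,
$$
\|w+\delta\Sigma w\|_p^p=1+p\delta\Re\sum_j(\Sigma w)_j\overline{w_j}|w_j|^{p-2}+O(\delta^2),
$$
uniformly in $w$ and $\zeta$. By Young's inequality, $|w_1||w_2|^{p-1}+|w_2||w_1|^{p-1}\le1$. Hence
$$
n_p(1,\delta)^p\le1+p\delta A_p+O(\delta^2),\qquad A_p=\frac1{\sin(2\pi/p)}+\frac1{\sin(\pi/p)} .
$$
Note that $A_p\sim3p/2\pi$ as $p\to\infty$.

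Now let $\eta=3\pi/5p$ and $\tau=5\pi/8p$, and take
$$
\zeta_1=i(\pi/2-\eta),\qquad\zeta_2=\tau+\pi i/2,\qquad\zeta_3=i(\pi/2+\eta).
$$
This triple lies in $\Tp$, and the $\ell_j$ do not depend on $p$. The numbers $\tanh\zeta_1$ and $\tanh\zeta_3$ are imaginary, while $\tanh\zeta_2=\coth\tau$. Since $|1+z|^p\ge1+p\Re z$, formula \eqref{Np} gives
$$
N_p(1,\delta)^p\ge1+p\delta B_p,\qquad
B_p=\frac{\ell_2\sinh^p\tau\,\coth\tau}{\ell_2\sinh^p\tau+(\ell_1+\ell_3)\sin^p\eta}.
$$
Since $\sin\eta/\sinh\tau\le24/25$, we have $B_p\sim8p/5\pi$. So $B_p>A_p$ for large $p$.
\end{proof}

\section{The resolvent of $T_E$}\label{S5}

For $p\ge2$ we use one explicit element of $\Kp$. Let $b(s)=\sin s$ for $0\le s\le\pi$ and $b(s)=0$ for $s\ge\pi$. Define $u_0$, with period $p\pi$, by
$$
u_0(\theta)=\begin{cases}-\sin\theta,&0\le\theta\le\pi,\\ \max\{b(\theta-\pi),\,b(p\pi-\theta)\},&\pi\le\theta\le p\pi.\end{cases}
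$$
It coincides with $-\sin\theta$ in a neighbourhood of $[0,\pi]$. On $(\pi,p\pi)$ it is a maximum of trigonometrically convex functions. Hence $u_0\in\Kp$.

Write $\lambda\neq\pm1$ as $\lambda=\tanh\zeta$ with $|\Im\zeta|\le\pi/2$. Then $(1+\lambda)/(1-\lambda)=e^{2\zeta}$. So, for $p\ge2$,
\begin{equation}\label{lens}
\lambda\in\Rp\iff p\,|\Im\zeta|\le p\pi/2-\pi .
\end{equation}

The invertibility in the next result is classical. We give a proof because we need uniformity in $E$.

\begin{proposition}\label{inv}
If $\lambda\notin\Rp$, then $\lambda I-T_E$ is invertible in $L^p(E)$, and the norm of its inverse is bounded independently of $E$.
\end{proposition}

\begin{proof}
By duality we may assume $p\ge2$. Let $\lambda=\tanh\zeta$. By \eqref{lens}, the distance from $p\Im\zeta$ to $p\pi/2+p\pi\mathbb Z$ is less than $\pi$. So some translate $u$ of $u_0$ is negative at both $p\Im\zeta$ and $p\pi/2$. By \eqref{U}, this means that $U_u(1,\lambda)<0$ and $U_u(0,1)<0$.

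Multiply $u$ by a positive constant so that $U_u(1,\lambda)<-1$. By compactness of the unit sphere of $\C^2$, there is $C$ such that
$$
|v|^p+U_u(v,w)\le C^p|\lambda v-w|^p,\qquad v,w\in\C .
$$
Let $f$ vanish off $E$. Then $U_u(f,Sf)\le0$ off $E$, so $\int_EU_u(f,Sf)\ge0$ by Lemma \ref{pos}. Hence $\|f\|_p\le C\|(\lambda I-T_E)f\|_p$.

Thus $\C\setminus\Rp$ contains no approximate eigenvalue of $T_E$, and so no boundary point of its spectrum. Being connected and unbounded, it lies in the resolvent set.
\end{proof}

\begin{theorem}\label{res}
Let $1<p<\infty$ and $\lambda\notin\Rp$. Then
\begin{equation}\label{Mp}
\sup_E\|(\lambda I-T_E)^{-1}\|^p=\sup_{\Tp}\ \frac{\sum_{j=1}^3\ell_j\,|\cosh\zeta_j|^p}{\sum_{j:\,\cosh\zeta_j\ne0}\ell_j\,|\lambda\cosh\zeta_j-\sinh\zeta_j|^p},
\end{equation}
where $E$ runs over all subsets of $\R$ of positive measure. The left side is unchanged if $E$ is restricted to unions of the intervals $I_1,I_2,I_3$.
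\end{theorem}

\begin{proof}
Denote the right side by $C^p$. Given a triple, let $E$ be the union of those $I_j$ for which $\cosh\zeta_j\ne0$. The function $f$ of Proposition \ref{test} vanishes off $E$, and the quotient in \eqref{Mp} equals $\|f\|_p^p/\|(\lambda I-T_E)f\|_p^p$. This proves the inequality $\ge$. By Proposition \ref{inv}, it also shows that $C<\infty$.

Put $\Phi(v,w)=C^p|\lambda v-w|^p-|v|^p$. Let $\varphi(\zeta)=\Phi(\cosh\zeta,\sinh\zeta)$ if $\cosh\zeta\neq0$, and $\varphi(\zeta)=0$ otherwise. By the definition of $C$, Proposition \ref{min} applies. The resulting $u$ satisfies $U_u\le\Phi$ on a dense set, hence everywhere. Also $U_u(0,w)=|w|^pu(p\pi/2)\le0$. So, for any $E$ and any $f$ vanishing off $E$, Lemma \ref{pos} gives
$$
0\le\int_EU_u(f,Sf)\le C^p\|(\lambda I-T_E)f\|_p^p-\|f\|_p^p .\qedhere
$$
\end{proof}

Near the spectrum, the bound is attained by the interval and takes the same form as for a normal operator.

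\begin{theorem}\label{near}
Let $p\ne2$. Each $t_0\in\partial\Rp\setminus\{\pm1\}$ has a neighbourhood in which, for $\lambda\notin\Rp$,
$$
\|(\lambda I-T)^{-1}\|=\sup_E\|(\lambda I-T_E)^{-1}\|=\frac1{\dist(\lambda,\Rp)}.
$$
\end{theorem}

\begin{proof}
Let $d=\dist(\lambda,\Rp)$. Theorem \ref{widom} gives $\|(\lambda I-T)^{-1}\|\ge1/d$. For the upper bound we may assume, by duality, that $p>2$.

Suppose that $\Im t_0>0$, and take $u(\theta)=u_0(\theta-p\pi/2+\pi)$. (If $\Im t_0<0$, take $u_0(\theta-p\pi/2)$ instead.) Then $U_u(0,w)=0$. Put $\Xi(t)=U_u(1,t)$, so that
$$
\Xi(\tanh\zeta)=|\cosh\zeta|^{-p}\,u(p\Im\zeta).
$$
By \eqref{lens}, near $t_0$ the function $\Xi$ is smooth and vanishes on $\partial\Rp$. Its gradient there is non-zero and points into $\Rp$. Also $|\Xi(t)|\le C(1+|t|)^p$ on $\C$. Hence, uniformly for $t_1\in\partial\Rp$ close to $t_0$,
$$
\Xi(t_1+h)\le\nabla\Xi(t_1)\cdot h+C(|h|^2+|h|^p),\qquad h\in\C .
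$$

Let $t_1$ be a point of $\Rp$ nearest to $\lambda$. The uniform convexity of $|\cdot|^p$ for $p\geq2$ gives $c>0$ such that
$$
|t_1+h-\lambda|^p-d^p\ge p\,d^{p-2}(t_1-\lambda)\cdot h+c\,(d^{p-2}|h|^2+|h|^p).
$$
The vector $t_1-\lambda$ is an inward normal of length $d$. So $p\,d^{p-2}(t_1-\lambda)=\kappa\nabla\Xi(t_1)$, where $0<\kappa\le C'd^{p-1}$. For small $d$ we have $C\kappa\le c\min\{1,d^{p-2}\}$. Therefore $\kappa\,\Xi(t)\le|t-\lambda|^p-d^p$ for all $t\in\C$. By homogeneity,
$$
\kappa\,U_u(v,w)\le|\lambda v-w|^p-d^p|v|^p .
$$
Integrating over $E$ as in the previous proof gives $d\|f\|_p\le\|(\lambda I-T_E)f\|_p$.
\end{proof}

\section{The norm of $aI+bT$ in rearrangement invariant spaces}\label{S6}

Let $X$ be a r.i.\ space on $(-1,1)$ with non-trivial Boyd indices. The norm of an operator in $X$ depends on which of the equivalent norms is used. We determine the best value that can be reached. Lower bounds for the norm of the Cauchy singular integral, in terms of the fundamental indices, were obtained by Karlovich, \cite{Kar}.

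We use the following form of Krivine's theorem, \cite[Theorem 2.b.6]{LT}. Let $q$ be $1/\underline\alpha_X$ or $1/\overline\alpha_X$. For every $n$ and every $\varepsilon>0$ there are disjointly supported, equimeasurable functions $x_1,\dots,x_n\ge0$ such that
\begin{equation}\label{kri}
(1-\varepsilon)\|c\|_{\ell^q}\le\Big\|\sum_ic_ix_i\Big\|_X\le(1+\varepsilon)\|c\|_{\ell^q},\qquad c\in\C^n .
\end{equation}

\begin{theorem}\label{ri}
Let $X$ be a r.i.\ space on $(-1,1)$ with $0<\underline\alpha_X\le\overline\alpha_X<1$, and let $a,b\in\C$. Then
$$
\|aI+bT\|_{X\to X}\ge\max\big\{N_{1/\underline\alpha_X}(a,b),\ N_{1/\overline\alpha_X}(a,b)\big\}.
$$
The right side is the infimum of the left side over all equivalent r.i.\ norms in $X$.
\end{theorem}

\begin{proof}
Write $A=aI+bT$. Let $q$ be as in \eqref{kri} and let $0<C<N_q(a,b)$. By Theorem \ref{norm}, there is a dyadic step function $f$ with $\|Af\|_q>C\|f\|_q$. Let $n$ be a large power of $2$. Let $c_1,\dots,c_n$ be the values of $f$ on the $n$ equal subintervals of $(-1,1)$, and put $d_i=(Af)^*(2i/n)$. If $n$ is large enough, then $\|d\|_{\ell^q}>C\|c\|_{\ell^q}$.

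Take $x_i$ as in \eqref{kri}, and equimeasurable simple functions $0\le y_i\le x_i$. Suppose that $y_1$ takes its positive values $\gamma_k$ on sets of measure $\mu_k$. Since $n\sum_k\mu_k\le2$, there are disjoint intervals $J_k\subseteq(-1,1)$ of length $n\mu_k$. Let $\tau_k\colon J_k\to(-1,1)$ be the increasing affine bijection, and put
$$
F=\sum_k\gamma_k(f\circ\tau_k)\chi_{J_k},\qquad G=\sum_k\gamma_k\big((Af)\circ\tau_k\big)\chi_{J_k}.
$$
By affine invariance, $G=\sum_k\chi_{J_k}A(\chi_{J_k}F)$. This is the average of $sA(sF)$ over all functions $s=\sum_k\pm\chi_{J_k}$. Hence $\|G\|_X\le\|A\|\,\|F\|_X$.

Now $F^*=(\sum_ic_iy_i)^*$ and $G^*\ge(\sum_id_iy_i)^*$. Letting $y_i\uparrow x_i$ and using the Fatou property, we obtain
$$
(1-\varepsilon)\|d\|_{\ell^q}\le(1+\varepsilon)\|A\|\,\|c\|_{\ell^q}.
$$
So $\|A\|\ge C$. This proves the inequality, for every equivalent r.i.\ norm.

For the last assertion, choose $1<q_0<1/\overline\alpha_X$ and $1/\underline\alpha_X<q_1<\infty$. Then $X\subseteq L^{q_0}$. Let $\mathcal B$ be the semigroup of linear operators which are contractions in both $L^{q_0}$ and $L^{q_1}$. By Boyd's theorem, \cite[Theorem 2.b.11]{LT},
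$$
\|f\|_\circ=\sup_{B\in\mathcal B}\|Bf\|_X
$$
is an equivalent norm in $X$. If $g^*\le f^*$, then $g=Bf$ for some $B\in\mathcal B$, by Calder\'on's theorem, \cite[Ch.~III, \S2]{BS}. So this norm is rearrangement invariant. If $0\le f_n\uparrow f\in X$, then $Bf_n\to Bf$ in $L^{q_0}$. Hence $\|Bf\|_X\le\liminf_n\|Bf_n\|_X$, which gives the Fatou property.

Every $B\in\mathcal B$ is a contraction for $\|\cdot\|_\circ$. So the norm of $A$ for $\|\cdot\|_\circ$ is at most $\max\{N_{q_0}(a,b),N_{q_1}(a,b)\}$. By the Riesz--Thorin theorem, $N_q(a,b)$ is continuous in $q$. Let $q_0\to1/\overline\alpha_X$ and $q_1\to1/\underline\alpha_X$.
\end{proof}

\section{The finite Hilbert transform in the Schatten classes}\label{S7}

Let $\mathcal S_p^n$ be the space of $n\times n$ matrices with the norm $\|A\|_p=(\operatorname{tr}|A|^p)^{1/p}$. The essential input of this section is the following result.

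\begin{theorem}[Hein\"avaara, \cite{He}]\label{hei}
Let $A,B$ be Hermitian matrices and let $p>0$. There are real functions $g_1,g_2\in L^p(0,1)$ such that $\|sA+tB\|_p=\|sg_1+tg_2\|_p$ for all $s,t\in\R$.
\end{theorem}

This isometry does not refer to the eigenvalues of $A+iB$. We show that it nevertheless controls them. For a function $G$ on $\C$ and a matrix $V$ with eigenvalues $\lambda_j$, repeated according to multiplicity, put $\Lambda_G(V)=\sum_jG(\lambda_j)$.

\begin{proposition}\label{jen}
Let $1<p<2$, $u\in\Kp$ and $G(z)=W_u(z^2)$. Then $\Lambda_G$ is continuous and plurisubharmonic. Moreover, with $A,B,g_1,g_2$ as in Theorem \ref{hei},
\begin{equation}\label{J}
\Lambda_G(A+iB)\le\int_0^1G(g_1+ig_2).
\end{equation}
\end{proposition}

\begin{proof}
Consider the even function
$$
k(z)=\int_0^\infty\log|1-c^2z^2|\,\frac{dc}{c^{1+p}}
=\frac{\pi|z|^p\cos\big(p(\frac\pi2-\arg z)\big)}{p\sin(p\pi/2)},\qquad0\le\arg z\le\pi .
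$$
The operator $d^2/d\eta^2+p^2$ is injective on $\pi$-periodic distributions. It maps $k(e^{i\eta})$ to point masses of size $2\pi$ at $\pi\mathbb Z$. It maps $G(e^{i\eta})=u(p\eta)$ to a positive measure. Hence
$$
G(z)=\int k(e^{-i\gamma}z)\,d\mu(\gamma)
$$
for a finite positive measure $\mu$ on $[0,\pi)$. The conclusion of Theorem \ref{hei} is preserved when $A+iB$ and $g_1+ig_2$ are both multiplied by $e^{-i\gamma}$. So it suffices to treat $G=k$. In that case
$$
\Lambda_k(V)=\int_0^\infty\log|\det(I-c^2V^2)|\,\frac{dc}{c^{1+p}},
$$
which is continuous and plurisubharmonic.

Let $dP(\tau)=d\tau/\pi(1+\tau^2)$ on $\R$. Every non-zero polynomial $q$ satisfies $\log|q(i)|\le\int\log|q|\,dP$, with equality if its zeros are real. Apply this to
$$
q(\tau)=\det\big(I-c^2(A+\tau B)^2\big).
$$
Subtract the corresponding equality for $\det(I-c^2\tau^2B^2)$, and integrate in $c$. Since $\Lambda_k(Y)=k(1)\|Y\|_p^p$ for Hermitian $Y$, and $\Lambda_k(iB)=k(i)\|B\|_p^p$, we obtain
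\begin{equation}\label{poi}
\Lambda_k(A+iB)\le k(i)\|B\|_p^p+k(1)\int_\R\big(\|A+\tau B\|_p^p-\|\tau B\|_p^p\big)\,dP(\tau).
\end{equation}

To justify the use of Fubini's theorem, fix $\nu\in(p-1,1)$. For real $x,y$,
$$
\int_0^\infty\Big|\log|1-c^2x^2|-\log|1-c^2y^2|\Big|\,\frac{dc}{c^{1+p}}\le C|x-y|^\nu(|x|+|y|)^{p-\nu}.
$$
Indeed, by homogeneity we may take $y=1$ and $0\le x\le1$. The left side is then bounded, and is $O\big((1-x)|\log(1-x)|\big)$ as $x\to1$. The ordered eigenvalues of $A+\tau B$ and $\tau B$ differ by at most the operator norm of $A$. So the absolute inner integral is $O((1+|\tau|)^{p-\nu})$, which is integrable with respect to $P$.

For $1\times1$ matrices the zeros of $q$ are real, so \eqref{poi} is an equality. Apply this equality to $g_1(x)+ig_2(x)$ and integrate in $x$. Fubini's theorem applies because
$$
\big||g_1+\tau g_2|^p-|\tau g_2|^p\big|\le p|g_1|(|g_1|+|\tau g_2|)^{p-1}.
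$$
It follows that $\int k(g_1+ig_2)$ equals the right side of \eqref{poi} with $g_1,g_2$ in place of $A,B$. By Theorem \ref{hei}, this replacement does not change its value. This proves \eqref{J}.
\end{proof}

For a matrix $A=(a_{jk})$, let $\mathcal HA=(-i\sgn(k-j)\,a_{jk})$.

\begin{theorem}\label{nc}
Let $1<p<\infty$ and $n\ge1$.
\begin{itemize}
\item[(a)] For real $a,b$ and any $E$ of positive measure, the norm of $aI+ibT_E$ in $L^p(E;\mathcal S_p^n)$ is $N_p(a,ib)$. In particular, the norm of $T$ is $\cot(\pi/2p^*)$.
\item[(b)] Every Hermitian matrix $A$ satisfies $\|\mathcal HA\|_p\le\cot(\pi/2p^*)\|A\|_p$. In particular, if $A,B$ are Hermitian and $A+iB$ is nilpotent, then
$$
\|B\|_p\le\cot(\pi/2p^*)\,\|A\|_p .
$$
\end{itemize}
\end{theorem}

\begin{proof}
The case $p=2$ is clear. The case $p>2$ follows from the case $p<2$ by duality, since $S$ is self-adjoint and $\mathcal H$ is skew-adjoint on Hermitian matrices. So let $1<p<2$.

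(a) The lower bound follows from Theorem \ref{norm}. For the upper bound we may take $E=\R$. Put $N=N_p(a,ib)$. Theorem \ref{main} gives $u\in\Kp$ with $U_u(v,w)\le N^p|v|^p-|av+ibw|^p$. Take $(v,w)=(x,iy)$ with $x,y$ real. For $G(z)=W_u(z^2)$ this reads
$$
G(x+iy)\le N^p|x|^p-|ax-by|^p .
$$
By \eqref{J} and Theorem \ref{hei}, all Hermitian $A,B$ satisfy
\begin{equation}\label{mat}
\Lambda_G(A+iB)\le N^p\|A\|_p^p-\|aA-bB\|_p^p .
\end{equation}
Let $f$ be Hermitian-valued with entries in $\mathcal D$. Then $-iSf$ is Hermitian-valued, and $F=f+Sf$ is entire and rapidly decreasing in the closed upper half-plane. Apply \eqref{mat} with $A=f(x)$ and $B=-i(Sf)(x)$. Lemma \ref{sub}, applied to $\Lambda_G\circ F$, yields $\|(aI+ibS)f\|\le N\|f\|$. For a general $f$, use this for $\left(\begin{smallmatrix}0&f\\f^*&0\end{smallmatrix}\right)$, where $f^*$ now denotes the adjoint matrix.

(b) Pichorides' inequality, \cite{P}, provides $c_p>0$ such that
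$$
G(x+iy):=c_p\Re(|x|+iy)^p\le\tan^p(\pi/2p)\,|x|^p-|y|^p,\qquad x,y\in\R .
$$
This $G$ is a positive multiple of $k(iz)$, so \eqref{J} applies to it. The matrix $A+i\mathcal HA$ is upper triangular with real diagonal, and $G\ge0$ on $\R$. Hence
$$
0\le\Lambda_G(A+i\mathcal HA)\le\tan^p(\pi/2p)\|A\|_p^p-\|\mathcal HA\|_p^p ,
$$
and $\tan(\pi/2p)=\cot(\pi/2p')$. Finally, a nilpotent matrix $A+iB$ is strictly upper triangular in a suitable orthonormal basis, and in that basis $B=\mathcal HA$.
\end{proof}

By the lower bound of Gohberg and Krein recalled in Section \ref{S1}, the constant in part (b) is the best one that is independent of $n$.

\end{document}
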